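\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ir}{[\tfrac1r]}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spa}{Spa}
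\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Torsors on the complement of a regular vertical divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Nisnevich conjecture for a Henselian regular local ring $R$ and a regular parameter $r$ whenever $R/(r)$ contains a field: generically trivial torsors over $R[1/r]$ under totally isotropic reductive $R$-groups are trivial. The dimension, the residue characteristic, and the ramification of $R$ are arbitrary. For split groups and non-Henselian $R$, we show that such torsors extend to $R$. The main step is a Quillen--Suslin theorem for flat formal deformations of an affine space that need not be smooth over any base. We prove it by lifting torsors to tubes and gluing the lifts along key polynomials, without resolution of singularities.
\end{abstract}

\maketitle
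\tableofcontents

\section{The Nisnevich conjecture for ramified rings and our main results}

Quillen asked in \cite{Qui76} whether finite projective modules over $R\ir$ are free when $R$ is a regular local ring and $r$ is a regular parameter. Nisnevich \cite[Conjecture 1.3]{Nis89} extended this question to torsors under reductive groups, and Fedorov \cite{Fed} discovered that the extension needs an isotropy assumption. A reductive group $G$ over a scheme $S$ is \emph{totally isotropic} if, in the decomposition $G^{\mathrm{ad}}\cong\prod_i\Res_{S_i/S}(G_i)$ with absolutely simple $G_i$, every $G_i$ contains $\mathbb{G}_{m,S_i}$ Zariski locally on $S$. The local form of the conjecture, see \cite[Conjecture 1.2]{Ces}, reads as follows.

\begin{conj}[Nisnevich]\label{conj}
Let $(R,\fm_R)$ be a regular local ring, let $r\in\fm_R\setminus\fm_R^2$, and let $G$ be a reductive $R$-group with $G_{R/(r)}$ totally isotropic. Every generically trivial $G$-torsor over $R\ir$ is trivial.
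\end{conj}

When $R$ contains a field, this is a theorem of \v{C}esnavi\v{c}ius \cite[Theorem 1.3 (1)]{Ces}, which builds on work of Bhatwadekar--Rao \cite{BR83} and Fedorov \cite{Fed}. In mixed characteristic, apart from the case of tori, the results in the literature are of two kinds.

Those of the first kind assume that $R$ is geometrically regular over a Dedekind ring. For $r$ in this Dedekind ring, \v{C}esnavi\v{c}ius treated quasi-split groups \cite[Theorem 1.3 (2)]{Ces} and Guo--Liu treated constant ones \cite{GL}. Liu \cite[Theorem 1.12]{Liu26} recently treated divisors that are smooth over the Dedekind ring, and deduced Conjecture~\ref{conj} when $R/(r)$ is unramified of mixed characteristic. Those of the second kind allow any ramification but bound the dimension. They include the quasi-split case in dimension $2$ with infinite residue field \cite{Nis89}, and the case $G=\GL_n$ in dimension $\le3$ by Gabber \cite{Gab81} and in dimension $4$ by Li \cite{Li26}.

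We remove both restrictions for vertical divisors.

\begin{thm}[\S\ref{pf-main}]\label{main}
Let $(R,\fm_R)$ be a regular local ring and let $r\in\fm_R\setminus\fm_R^2$ be such that $R/(r)$ contains a field. Let $G$ be a reductive $R$-group with $G_{R/(r)}$ totally isotropic, and let $E$ be a generically trivial $G$-torsor over $R\ir$.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item If $R$ is Henselian, then $E$ is trivial.
\item If $G$ is split, then $E$ extends to a $G$-torsor over $R$. It is trivial if, in addition, $R$ is Henselian along $(r)$.
\end{enumerate}
\end{thm}

A typical example is
\[
R=\bZ_p[[r,z_1,\dots,z_n]]/(p-rF)
\]
with $F$ an arbitrary power series. The fiber at $p$ is the union of $\{r=0\}$ and of the arbitrary hypersurface $\{F=0\}$, so $R$ is in general not geometrically regular over any Dedekind ring. Together with Liu's result, Theorem~\ref{main} gives the following statement, in which no assumption is made on the ramification of $R$.

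\begin{cor}
Conjecture {\upshape\ref{conj}} holds if $R$ is Henselian and $R/(r)$ is unramified, that is, if $R/(r)$ either contains a field or has its residue characteristic as a regular parameter.
\end{cor}

We do not prove the full conjecture. We leave open the case when $R/(r)$ is itself ramified, as well as the extension of torsors under nonsplit groups over non-Henselian $R$. Triviality in Theorem~\ref{main}~(2) for general $R$ would follow from the Grothendieck--Serre conjecture for $R$, which we do not address.

The arguments in \cite{Ces} and \cite{Liu26} fiber $\Spec R$ into smooth curves. In the example above this is not possible in general, but it is possible modulo $r$. We use this to reduce Theorem~\ref{main} to the following result.

\begin{thm}[\S\ref{pf-poly}]\label{poly}
Let $\cO$ be a complete discrete valuation ring with uniformizer a prime number $p$ and residue field $k$, and let $G$ be a totally isotropic reductive $\cO$-group. Let $B$ be an $r$-torsion free, $r$-adically complete $\cO[r]$-algebra with an $\cO$-isomorphism $B/(r)\cong k[Z_1,\dots,Z_n]$. Every generically trivial $G$-torsor over $B\ir$ is trivial.
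\end{thm}

For vector bundles over Tate algebras this is a theorem of L\"utkebohmert \cite{Lut77}. In general $B\ir$ is only approximately a Tate algebra, and translations of the $Z_i$ do not act on it. They do act on a tube around it in an affine space, and this makes the relevant torsors over the tube trivial (\S\ref{sec-tubes}). So we need to lift our torsor to the tube. An integral structure, which we build in \S\ref{sec-lines}, provides lifts locally on the Berkovich spectrum. In \S\ref{sec-glue} we glue them one variable at a time, by cutting along the circles $|y|=t$ for key polynomials $y$ (\S\ref{sec-cuts}). Each variable raises the homotopical degree of the gluing problem, so we work with the entire space of lifts.

Several ideas are borrowed. Key polynomials are due to MacLane \cite{Mac36} and Vaqui\'e \cite{Vaq07}, and the induction through discs over valued fields follows van der Put \cite{vdP82}. The space of lifts is modeled on left Kan extension from smooth algebras, as in \cite[Appendix A]{EHKSY}. The reduction in \S\ref{sec-Nis} uses approximation in the style of Elkik \cite{Elk73} and a dilation trick that goes back to Quillen and Roitman \cite{Qui76,Roi79} and is also central in \cite{Liu26}.

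\subsection{Notation and conventions}\label{conv}
Until \S\ref{pf-main}, we let $\cO$, $k$, and $G$ be as in Theorem~\ref{poly}. We fix an embedding $G\subset\GL_d$; the quotient $\GL_d/G$ is affine. For an $\cO[r]$-algebra $A$, we write $A^h$ and $\wh A$ for its Henselization and its completion along $(r)$. A torsor over $\wh A\ir$ is \emph{pointwise trivial} if it is trivial over the completed residue field of every point of the Berkovich spectrum. We view groupoids as spaces and write $|X_\bullet|$ for geometric realization. We use the following results.
\begin{enumerate}[label={\upshape(\Alph*)}]
\item\label{A} For an $r$-torsion free $A$, we have $H^1(A^h\ir,G)\cong H^1(\wh A\ir,G)$, and the sections of a torsor over $A^h\ir$ are dense in its sections over $\wh A\ir$, see \cite[Proposition 5.4.21, Theorem 5.8.14]{GR03}. Thus, if $A$ is a filtered colimit of $r$-torsion free $A_i$, then torsors over $\wh A\ir$ descend to some $\wh{A_i}\ir$, and so does their triviality: apply the above to $\varinjlim\wh{A_i}$.
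\item\label{B} For a Noetherian $A$, torsors over $\wh A\ir$ glue along rational covers of $\Spa(\wh A\ir,\wh A)$. For vector bundles, see \cite{Hub94} and \cite[Theorem 2.7.7]{KL15}. The case of $G$ follows because $\GL_d/G$ is affine.
\item\label{C} Generically trivial $G$-torsors over valuation rings are trivial \cite{Guo24}. By cutting with regular parameters, it follows that a generically trivial $G$-torsor over a regular ring is trivial over every residue field.
\end{enumerate}

\section{Torsors over analytic lines and integral structures}\label{sec-lines}

Total isotropy enters only through the following analytic form of the Horrocks theorem.

\begin{lemma}\label{horrocks}
Let $A$ be an $r$-torsion free, $r$-adically complete $\cO[r]$-algebra.
\begin{enumerate}[label={\upshape(\alph*)}]
\item Suppose that $A$ is Noetherian and that the analytic projective line over $A\ir$ is the union of quasi-compact opens $U$ and $U'$ that contain the sections $0$ and $\infty$, respectively. A $G$-torsor over $U$ that is trivial over $U\cap U'$ is trivial along $0$.
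\item A $G$-torsor over $A\langle T\rangle\ir$ that is trivial over $A\langle T,\frac1q\rangle\ir$ for a monic $q\in A[T]$ is trivial along $T=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), we glue with the trivial torsor over $U'$. By GAGA \cite[Chapter II, \S9]{FK18}, applied to the associated vector bundle and to its reduction to $G$, we obtain a $G$-torsor over $\bP^1_{A[1/r]}$ that is trivial at infinity. Since $G$ is totally isotropic, such a torsor is trivial over the affine line by \cite[Theorem 4.2]{CF}. In (b), we reduce to a Noetherian $A$ by \ref{A} and take $U=\{|T|\le1\}$ and $U'=\{|q|\ge1\}$.
\end{proof}

Next we treat deformations of the affine line over a valuation ring.

\begin{lemma}\label{disc}
Let $A$ be as in Lemma {\upshape\ref{horrocks}} and let $\pi\in A$ define its topology. Suppose that $A/\pi^2\cong(V/\pi^2)[f]$, compatibly with $\pi$, for a valuation ring $V$ of rank $1$ with a pseudo-uniformizer $\pi$. Every pointwise trivial $G$-torsor $E$ over $A[\frac1\pi]$ is trivial.
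\end{lemma}

\begin{proof}
The ring $V[f]$ is coherent, and hence so are the $A/\pi^j$. Let $q\in A$ lift a monic polynomial. We claim that a finitely presented $A/\pi^j$-module has bounded $q$-power torsion. By d\'evissage, we may assume that the module is killed by $\pi$, and we write it as $V[f]^b/Q$. Since $\pi,q$ is a regular sequence, its $q$-power torsion lies in $Q^{\vee\vee}/Q$. This last module is finitely presented and vanishes over the Gauss valuation ring, so it is killed by $\pi$ and by a primitive polynomial. It is therefore a module over a zero-dimensional ring, and the claim follows.

As $E$ is trivial at the Gauss point, by \ref{A} it is trivial over $A'[\frac1\pi]$, where $A'=A\langle\frac1q\rangle$ for some $q$ as above. Let $\mathcal V$ be the vector bundle of $E$, let $N'\subset\mathcal V\otimes_AA'$ be the free $A'$-lattice given by the trivialization, and set $N=\mathcal V\cap N'$. We show that $N$ is finite projective over $A$ and spans $N'$. After adding a complement and enlarging $q$, we may assume that $\mathcal V$ is free. Since $A=A[\frac1\pi]\cap A'$, there are a free $A$-lattice $N_0$ and a $j$ with $\pi^jN_0\subset N\subset N_0$ and $N'\subset N_0\otimes_AA'$. Then $N/\pi^{j+1}N_0$ is the kernel of the map from $N_0/\pi^{j+1}$ to the finitely presented $(A/\pi^{j+1})[\frac1q]$-module $(N_0\otimes_AA')/N'$. Thus $N$ spans $N'$ and, by the claim, $N/\pi$ is finitely presented.

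Every divisor of $\pi$ in $V$ lifts to a divisor $v$ of $\pi$ in $A$, and $N/v\to N'/v$ is injective. Hence $N/\pi$ is flat over $V/\pi$ and its fiber over the residue field $\kappa$ of $V$ is torsion free over $\kappa[f]$. By the fibral criterion, $N/\pi$ is projective, and so is the complete, $\pi$-torsion free module $N$.

Since $\GL_d/G$ is affine and $A=A[\frac1\pi]\cap A'$, the reduction to $G$ extends over $A$. The resulting torsor is generically trivial over $\kappa[f]$, so it is trivial there by \cite[Corollaire 3.10]{Gil02}. By Hensel's lemma, it is trivial over $A$.
\end{proof}

The following integral structures will supply the local lifts to tubes.

\begin{prop}\label{lattice}
Let $B$ be a Noetherian, $r$-torsion free, $r$-adically complete $\cO[r]$-algebra, with $k$ infinite, and let $E$ be a pointwise trivial $G$-torsor over $B\ir$. There are a finite rational cover $\{U_\alpha\}$ of $X=\Spa(B\ir,B)$ and sections $\sigma_\alpha\in E(U_\alpha)$ whose transition maps lie in $G(\mathscr O^+_X(U_\alpha\cap U_\beta))$.
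\end{prop}

\begin{proof}
We need a global section of the sheaf $E(\mathscr O_X)/G(\mathscr O_X^+)$, whose sections we call lattices. Its stalk at a point with residue field $\kappa$ and valuation ring $V$ is $E(\kappa)/G(V)$. We first interpolate canonically between two lattices $\ell_1,\ell_2$ in this stalk by means of a nonzero $c\in V$.

Suppose that $G$ is split, with maximal torus $T$. Then $G(\kappa)=G(V)T(\kappa)G(V)$. Indeed, let $\Delta$ be the extremal matrix coefficient of a regular dominant weight, which is invertible exactly on the big cell. As $k$ is infinite, we may translate $g\in G(\kappa)$ on both sides by $G(V)$ so that $\Delta(g)$ generates the content of the function $(x,y)\mapsto\Delta(xgy)$. Then $g=u^-tu^+$, and the $V$-points of the flag varieties defined by $u^\pm$ stay in the open cells, so the $u^\pm$ are integral. The analogous contents for all dominant weights determine $t$ up to $T(V)$ and the Weyl group.

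Fix a smooth subdivision of the dominant cone of cocharacters such that, on each of its cones, no difference of two weights of $G\subset\GL_d$ changes sign. We may write
\[
\ell_1=\sigma G(V),\qquad \ell_2=\sigma\lambda G(V),\qquad\lambda=\textstyle\prod_je_j(t_j),
\]
where the $e_j$ are the primitive generators of one cone and $t_j\in V$. Let $t_j'$ generate the ideal $(t_j,c)$ and set $\lambda'=\prod_je_j(t'_j)$. The lattice $\ell_c=\sigma\lambda'G(V)$ does not depend on $\sigma$. To see this, note that $|\mu(\lambda')|$ lies between $1$ and $|\mu(\lambda)|$ for every difference of weights $\mu$, so if $g$ and $\lambda^{-1}g\lambda$ are integral matrices, then so is $\lambda'^{-1}g\lambda'$. We have $\ell_c=\ell_1$ if $c$ is a unit, and $\ell_c=\ell_2$ if every $t_j$ divides $c$.

A general $G$ splits over a finite \'etale Galois extension of $\cO$, and we choose the subdivision to be Galois stable. Then $\ell_c$ descends to an extension of $E_\kappa$ to a torsor over $V$, which is a lattice by \ref{C}. The decompositions above spread out from a point to a neighborhood. Thus, if $\ell_1$, $\ell_2$, and $c$ are sections over an open of $X$, then so is $\ell_c$.

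Lattices exist locally on the compact Berkovich spectrum of $B\ir$. By induction on the size of a cover, it suffices to start with lattices $\ell_i$ over opens $W_i$ of this spectrum, $i=1,2$, and to build a lattice near a given compact $K\subset W_1\cup W_2$. Functions separate points, so by forming maxima and minima we find a section $c$ of $\mathscr O_X^\times/(\mathscr O_X^+)^\times$ with $|c|>1$ on $K\setminus W_2$ and $|c|<|r|$ on $K\setminus W_1$. On a small quasi-compact neighborhood of $K$ and for large $j$, the lattices $\ell_1$ over $\{|c|\ge1\}$, $\ell_{c^j}$ over $\{|r|\le|c|\le1\}$, and $\ell_2$ over $\{|c|\le|r|\}$ glue.
\end{proof}

\section{Cutting approximate polydiscs along key polynomials}\label{sec-cuts}

We introduce the class of rings on which we will induct. The point is that it is stable under passage to the circles defined by key polynomials.

\subsection{The setup}\label{setup}
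In \S\S\ref{sec-cuts}--\ref{sec-glue} we assume that $k$ is countably infinite. Let $\Gamma$ be the free abelian group on $r$ and $s$, whose elements we call \emph{monomials}. We embed it densely into $\mathbb R_{>0}$ by $|r|=\frac12$ and $|s|=\frac13$. We set
\[
M=\{m\in\Gamma:|m|\le1\},\qquad\Lambda=\cO[M].
\]
By Perron's algorithm, $M$ is a filtered union of free monoids, as is the analogous monoid in any finitely generated subgroup of $\mathbb R_{>0}$. The ideal $\fm\subset\Lambda$ generated by $M\setminus\{1\}$ is flat and idempotent, and ``almost'' refers to it. We fix $\varpi\in M$ such that $\theta=|\varpi|$ satisfies $|r|<\theta^2<1$.

By a \emph{$\Lambda$-ring} we mean an $r$-torsion free $\Lambda$-algebra $A$. Its \emph{gauge} is the seminorm on $A\ir$ given by $\|a\|=\inf\{|m|:a\in mA\}$. We write $A_{<\eta}$ for the open ball of radius $\eta\le1$ and $A/\eta$ for $A/A_{<\eta}$. Multiplicativity of the gauge may be checked in $A/\eta$ for any $\eta<1$.

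The letter $H$ denotes a countable valued field of rank $1$ that contains $k(r,s)$ with its monomial absolute value. A \emph{curve} is a localization $C$ of some $H[Z]$, equipped with a multiplicative seminorm that extends the absolute value of $H$. For a curve $C$, or for $C=H$, we use the Gauss seminorm to define the $\Lambda$-ring
\[
C_n=k+\{a\in C[Z_1,\dots,Z_n]:|a|<1\}=C_0\otimes_\Lambda\Lambda[Z_i/m:|m|>1].
\]
An \emph{$n$-polydisc} is a $\Lambda$-ring $A$ that has a $\Lambda$-isomorphism $A/\eta\cong H_n/\eta$ for some $H$ and some $\eta<\theta$. In particular, then $A=\Lambda+A_{<1}$.

An element $g\in C$ is a \emph{quasi-unit} if $|gg'-1|<1$ for some $g'\in C$, that is, if its leading form is a unit of the associated graded ring. If all the elements of nonzero seminorm are quasi-units, then $C_n/\eta=H'_n/\eta$, where $H'$ is the valued field defined by the seminorm. Finally, we say that $C_n$ is \emph{lci} if $\bL_{C_n/k[M]}$ has Tor-amplitude in $[-1,0]$.

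\begin{lemma}\label{lci}
The ring $H_n$ is lci. The same holds with $\Gamma$ replaced by any finitely generated $\Gamma\subset\Gamma'\subset H^\times$ on which the absolute value is injective.
\end{lemma}

\begin{proof}
We may assume that $n=0$. Let $V$ be the valuation ring of $H$. Since $H_0\otimes^{\mathbf L}_{k[M]}k=k$ and $H_0\to V$ is an almost isomorphism, we have $\bL_{H_0/k[M]}=\fm\otimes\bL_{V/k[M]}$, see \cite[\S8.1]{GR03}. The complexes $\bL_{k[M]/\bF_p}$ and $\bL_{V/\bF_p}$ are flat modules in degree $0$, the latter by \cite[Theorem 6.5.8, Corollary 6.5.21]{GR03}. It remains to note that tensoring with $\fm$ turns flat $V$-modules into flat $H_0$-modules.
\end{proof}

For a variable $Y$ and a real number $t>0$, we set
\[
Q_{\le t}=\Lambda[Y/m:|m|>t],\qquad Q_{=t}=Q_{\le t}[m/Y:|m|<t],\qquad Q_{\le0}=\textstyle\bigcup_tQ_{\le t}.
\]

\begin{lemma}\label{cut}
Let $C$ be a curve. Let $y\in H[Z]$, with $\rho=|y|>0$, be such that $y$ is not a quasi-unit but all nonzero polynomials of smaller degree are. We view $C_n$ as an algebra over $Q=Q_{\le\rho}$ via $Y\mapsto y$.
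\begin{enumerate}[label={\upshape(\alph*)}]
\item For $0\le t\le\rho$, the formula $|\sum g_iy^i|_t=\max|g_i|t^i$, where $\deg g_i<\deg y$, defines a multiplicative seminorm on $C$. For it, the quasi-units of $C$ remain quasi-units and $y$ is not one.
\item We have $C_n\otimes^{\mathbf L}_QQ_{\le t}=(C,|\cdot|_t)_n$ and, for $t>0$, also $C_n\otimes^{\mathbf L}_QQ_{=t}=(C[\frac1y],|\cdot|_t)_n$. These rings are lci if $C_n$ is.
\item For all but countably many $t$, which we call \emph{generic}, every nonzero element of $(C[\frac1y],|\cdot|_t)$ is a quasi-unit.
\end{enumerate}
\end{lemma}

\begin{proof}
The leading forms of the nonzero $g_i$ are units of a graded domain, and that of $y$ is not. So there is no cancellation: $|\cdot|_\rho=|\cdot|$, and a quasi-unit $g=\sum g_iy^i$ satisfies $|g_0|=|g|$. This applies to a product of two polynomials of degree $<\deg y$. Thus, for $0<t<\rho$, the graded ring of $(H[Z],|\cdot|_t)$ is a polynomial ring in the leading form of $y$ over a domain, and $|\cdot|_t$ is multiplicative. The case $t=0$ follows in the limit. The polynomials inverted in $C$ are quasi-units and keep their seminorm, so $|\cdot|_t$ extends to $C$. The inequalities $|\cdot|_0\le|\cdot|_t\le|\cdot|$ give the rest of (a). For (c), take $t$ multiplicatively independent of the nonzero values of $|\cdot|$. Then a single term $g_iy^i$ dominates in each expansion.

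For (b), let $\fa=\sum_{|m|>\rho}\Lambda m^{-1}$, which is a flat $\Lambda$-module. For $|m|<\rho$, the $Q$-algebras $Q[Y/m]$ and $Q[m/Y]$ have flat resolutions $\fa\otimes_\Lambda Q[S]\to Q[S]$ given by multiplication by $e=mS-Y$ and $e=YS-m$, respectively. After base change to $C_n$, this map is injective and its cokernel is $r$-torsion free. Indeed, if $be\in C_n[S]$ with $b\in C_n[S]\ir$, then $\rho|b|\le1$. Equality is impossible, since the leading form of $y$ divides no nonzero element of $k[S]$, so $b\in\fa C_n[S]$. By passing to colimits, and by applying the second case to $|\cdot|_t$, we see that the derived tensor products in (b) are the subrings generated by $C_n$ and the relevant $y/m$ and $m/y$. The expansions in powers of $y$ identify these subrings as claimed. The resolutions also show that the relative cotangent complexes have Tor-amplitude in $[-1,0]$.
\end{proof}

These cuts carry over to approximations of $C_n$, with an arbitrarily small loss of precision.

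\begin{lemma}\label{transport}
In Lemma {\upshape\ref{cut}}, let $A$ be a $\Lambda$-ring with $A/\eta\cong C_n/\eta$, and let $\eta<\eta'<\theta$. There is a $Q$-algebra structure $Y\mapsto y_A$ on $A$ for which the isomorphism $A/\eta'\cong C_n/\eta'$ is $Q$-linear. For it,
\[
A_{\le t}=A\otimes^{\mathbf L}_QQ_{\le t}\qquad\text{and}\qquad A_{=t}=A\otimes^{\mathbf L}_QQ_{=t}
\]
are $\Lambda$-rings that agree modulo $\eta'$ with the rings in Lemma {\upshape\ref{cut}~(b)}. For generic $t$, the ring $A_{=t}$ is an $n$-polydisc.
\end{lemma}

\begin{proof}
Choose $m_0$ with $\rho<|m_0|<\rho\eta'/\eta$, and let $y_A/m_0\in A$ correspond to $y/m_0$ modulo $\eta$. Then, for every $|m|>\rho$, the element $y_A/m$ lies in $A$ and corresponds to $y/m$ modulo $\eta'$. The derived tensor products become discrete both after inverting $\varpi$ and, by Lemma~\ref{cut}, after derived reduction modulo $\varpi$. So they are discrete and $\varpi$-torsion free. The rest follows by base change.
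\end{proof}

In the same way, we may make $A$ an algebra over $\Lambda[Z_i/m:|m|>1]$ compatibly with the isomorphism $A/\varpi\cong C_n/\varpi$.

\section{Torsors over tubes}\label{sec-tubes}

We now trivialize torsors over the tube of radius $\theta$ around a polydisc. We use the following description of dilatations.

\subsection{Dilatations}\label{dil}
Let $P$ be a $\Lambda$-ring and let $J\subset P$ be an ideal containing $\varpi$ such that $\bL_{(P/J)/(P/\varpi)}$ has Tor-amplitude in $[-1,0]$. This complex is then $N[1]$ for a flat module $N$, and $J/J^2$ is an extension of $N$ by the free module on the class $[\varpi]$. By Quillen's theorem on quasi-regular ideals \cite{Qui70}, we have $\bigoplus J^j/J^{j+1}=\Sym(J/J^2)$. Dehomogenizing the Rees algebra gives
\[
P[J/\varpi]/\varpi\cong\Sym_{P/J}(J/J^2)/([\varpi]-1).
\]
This ring depends only on $P/\varpi^2$ and the image of $J$ in it. It has a filtration with associated graded $\Sym N$, so it is flat over $P/J$.

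\begin{prop}\label{tube}
Let $\Gamma'\subset H^\times$ be as in Lemma {\upshape\ref{lci}}, with monoid $M'$. Let $P$ be a polynomial ring over $\cO[M']$ in any set of variables $x_i$, equipped with a surjection of $\cO[M']$-algebras $P\to H_0/\varpi$ with kernel $J$, and set
\[
W=P[J/\varpi,\ p/\varpi^2][Z_1,\dots,Z_n].
\]
Every pointwise trivial $G$-torsor $E$ over $\wh W\ir$ is trivial.
\end{prop}

\begin{proof}
\emph{The reduction of $W$.} Set $\ov P=P/p$ and $f=p/\varpi^2$, so that $P[f]/\varpi^2$ is a polynomial ring in $f$ over $\ov P/\varpi^2$. Let $\ov W=\ov P[J/\varpi][Z_1,\dots,Z_n]$. We lift $\ov P\to H_0/\varpi$ to a map $\ov P\to H_0$, which splits off $[\varpi]$ in \S\ref{dil}. By Lemma~\ref{lci} and \S\ref{dil},
\[
W/\varpi=(\ov W/\varpi)[f]\qquad\text{and}\qquad\ov W/\varpi=\Sym_{H_0/\varpi}(N)[Z_1,\dots,Z_n].
\]
With $V$ the valuation ring of $H$, the transitivity triangle gives an almost exact sequence
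\[
0\to N\xrightarrow{\ d\ }\Omega_{\ov P/\bF_p}\otimes V/\varpi\to\Omega_{V/\bF_p}/\varpi\to0,
\]
whose last term is flat over $V/\varpi$. The middle term is almost isomorphic to the free module on the $dx_i$, the $d\log m_j$ for a basis $m_j$ of $\Gamma'$, and the $du_l$ for lifts $u_l\in\cO$ of a $p$-basis of $k$. Here we use that every class in $\Gamma'/(\Gamma')^p$ has representatives in $M'$ of absolute value arbitrarily close to $1$. We introduce a variable $\lambda_*$ for each of these basis elements and for each $Z_i$. Then $d$ induces a map of graded rings
\[
\ov W/\varpi\to(V/\varpi)[\lambda_*],\qquad g\mapsto g^*,
\]
which is almost injective with almost flat cokernel. It therefore preserves the gauges that exceed $\theta$. In particular, the gauges of $\ov W$ and $W$ are multiplicative.

\emph{Triviality on a generic part.} Let $\Sigma$ be the multiplicative set of those $g\in W\ir$ of nonzero gauge whose leading form does not involve $f$. Let $W_g$ and $W_\Sigma$ be the closed unit balls in the localizations of $W\ir$ at $g$ and at $\Sigma$, for the multiplicative extension of the gauge. Let $V'$ be the valuation ring defined by the gauge of $\ov W$. By writing fractions with denominators of gauge close to $1$, we see that $W/\varpi=(\ov W/\varpi)[f]$ induces
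\[
W_\Sigma/\pi^2\cong(V'/\pi^2)[f]
\]
for any monomial $\pi$ with $\theta<|\pi|^2<1$. By Lemma~\ref{disc} and \ref{A}, the torsor $E$ is trivial over $\wh{W_g}\ir$ for some $g\in\Sigma$. We scale $g$ so that $\theta<\|g\|<1$.

\emph{A generic translation.} Up to a term of smaller gauge, $g$ is a sum of homogeneous elements $g_j\in\ov W/\varpi$. Let $e$ be the largest degree with $\|g_e\|=\|g\|$. Since $k$ is infinite, we may give the $\lambda_*$ values in $\cO$, almost all zero, such that $|g_e^*(\lambda)|=\|g\|$. Consider the substitution
\[
x_i\mapsto x_i+\varpi\lambda_{x_i}T,\quad m_j\mapsto m_j(1+\varpi\lambda_{m_j}T),\quad u_l\mapsto u_l+\varpi\lambda_{u_l}T,\quad Z_i\mapsto Z_i+\lambda_{Z_i}T.
\]
It extends to $\cO$ because $\cO$ is $p$-adically formally \'etale over $\bZ[u_l]$. On $P$ it is the identity modulo $\varpi$, and it multiplies $\varpi$ by a unit. So it defines a ring map
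\[
\tau\colon\wh W\to\wh W\langle T\rangle\qquad\text{with}\qquad\tau|_{T=0}=\mathrm{id}
\]
that does not increase gauges. By Hensel's lemma, $\tau^*G\cong G$ compatibly with the identity at $T=0$.

Modulo $\varpi$, the map $\tau$ sends $\nu\in N$ to $\nu+\nu^*(\lambda)T$. Hence the coefficients of $T^j$ in $\tau(g)$ have gauge $<\|g\|$ for $j>e$, and the coefficient $c$ of $T^e$ equals $g_e^*(\lambda)$ up to a term of smaller gauge. The leading form of $c$ thus comes from the field $H$, so $c$ is a unit of $\wh W\ir$. Let $A$ be the closed unit ball of $\wh W\ir$. Then $\tau(g)/c$ lies in $A\langle T\rangle$ and differs from a monic polynomial $q$ by an element of gauge $<1$. Consequently, $\tau$ extends to a map $\wh{W_g}\ir\to A\langle T,\frac1q\rangle\ir$, and $\tau^*E$ is trivial over the target. Lemma~\ref{horrocks}~(b) shows that $E$ is trivial.
\end{proof}

\section{Gluing lifts to tubes}\label{sec-glue}

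We organize the lifts of torsors to tubes into a space $L(A)$, and we show that for polydiscs this space may be computed locally on the Berkovich spectrum.

\subsection{The functor $\sF$}\label{F}
For a $\Lambda$-ring $R$, we set $R^\dagger=\varinjlim\wh{R_0}\ir$, where $R_0$ runs over the finitely generated $\cO[r]$-subalgebras of $R[p/\varpi^2]$. We let $\sF(R)$ be the colimit of the groupoids of pointwise trivial $G$-torsors over the $\wh{R_0}\ir$. The functor $\sF$ commutes with filtered colimits and satisfies $\sF(R)=\sF(R^h)$. By \ref{A}, the triviality of an object of $\sF(R)$ may be tested over $R[p/\varpi^2]^\wedge\ir$.

\subsection{The space of lifts}\label{L}
A \emph{pair} $(R,I)$ consists of a $\Lambda$-ring $R=R^h$ and an ideal $I$ with $I^2\subset\varpi I$. For an ideal $I$ of any $\Lambda$-ring $P$, we set
\[
I^\flat=\textstyle\sum_{j\ge1}\varpi^{1-j}I^j\qquad\text{and}\qquad P^\flat=P+I^\flat\subset P\ir.
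\]
The Henselization of $(P^\flat,I^\flat)$ is the universal pair that receives a map from $(P,I)$. We have $P[I/\varpi]=P+\varpi^{-1}I^\flat$, so $P^\flat$ and the tube $P[I/\varpi]$ define the same topology on $P\ir$. We call the resulting pair \emph{free} if $P$ is a polynomial $\Lambda$-algebra in finitely many variables and $I$ is finitely generated.

Let $L$ be the left Kan extension of $\sF$ from free pairs to all pairs, formed in spaces. Free pairs are compact, so $L$ commutes with filtered colimits, and the natural map $L\to\sF$ is an equivalence on filtered colimits of free pairs. For a $\Lambda$-ring $A$, we set
\[
L(A)=L(A^h,0).
\]

A \emph{resolution} of $A$ is a simplicial $\Lambda$-ring $R_\bullet$ with a surjection onto $A$ whose kernel $I_\bullet$ is acyclic and satisfies $I_j^2\subset\varpi I_j$. Then $R_\bullet^h$ is a resolution of $A^h$, because Henselization is flat and commutes with quotients, so it preserves the matching maps and their surjectivity. The lifts to $R_\bullet^h$ of a map from a free pair to $(A^h,0)$ form a torsor under a power of the acyclic kernel, so they form a contractible simplicial set. As $L$ is a colimit of functors corepresented by free pairs, we get
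\begin{equation}\label{res}
|L(R^h_\bullet,I_\bullet R_\bullet^h)|\simeq L(A).
\end{equation}
Suppose that $P\to A$ is a surjection from a filtered colimit of polynomial $\Lambda$-algebras. By successively adjoining variables $w$ to kill cycles, we obtain a resolution by $P$-algebras $R_j=P[w]^\flat$, where the $w$ map to $0$ in $A$ and $\flat$ refers to the kernel of the map to $A$. For it, \eqref{res} reads $|\sF(R_\bullet)|\simeq L(A)$. Using a variable for every element and every cycle makes this resolution functorial in $A$.

\begin{lemma}\label{integral}
For a $\Lambda$-ring $A$, let $A^\circ$ be the closed unit ball of $A^h\ir$. The map from the classifying space of the group $G(A^\circ)$ to $\sF(A)$ factors naturally through $L(A)$.
\end{lemma}

\begin{proof}
Let $(R,I)$ be a term of the Henselized functorial resolution. Let $R^+$ be the set of those elements of $\bigcup_{|m|>\sqrt\theta}m^{-1}R$ whose image lies in $A^\circ$. It surjects onto $A^\circ$ with kernel $I^+=\bigcup_{|m|>\sqrt\theta}m^{-1}I$. We have $(I^+)^2\subset I$ and $R^+\subset m^{-1}R+I^+$ for every $|m|<1$, so $R^+$ is a ring. The ideal $I^+$ is Henselian, because it is nilpotent modulo $\varpi I^+$, which is a Henselian ideal of $R$. Since $I^+_\bullet$ is acyclic and $G$ is smooth, $G(R_\bullet^+)\to G(A^\circ)$ is a trivial Kan fibration. The desired map is $BG(A^\circ)\simeq|BG(R^+_\bullet)|\to|\sF(R_\bullet)|$.
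\end{proof}

The next statement is the Mayer--Vietoris property of $L$ for one cut.

\begin{prop}\label{MV}
In the setting of Lemma {\upshape\ref{transport}}, suppose that $C_n$ is lci. For generic $t$ with $\theta\rho<t<\rho$, set $A_{\ge t}=A[m/y_A:|m|<t]$. There are factorizations $L(A)\to L'_t\to L(A_{\ge t})$, compatible as $t$ increases, such that
\[
L(A)\simeq L(A_{\le t})\times_{L(A_{=t})}L'_t\qquad\text{and}\qquad\varinjlim_{t\to\rho}L'_t\simeq L(A_{=\rho}).
\]
\end{prop}

\begin{proof}
Let $P=Q[Z_i/m:|m|>1][x]$, with one variable $x$ for each element of $A$ whose reduction lies in $C_0/\varpi\subset C_n/\varpi$. The map $P\to A$ is surjective, and we let $R_\bullet$ be a resolution built from it as in \S\ref{L}.

Let $Q'$ be one of $Q_{\le t}$, $Q_{=t}$, $Q_{=\rho}$. The ideal $\varpi^{-1}I_j$ is the augmentation ideal of a tube, so $I_j/\varpi I_j$ is flat over $A/\varpi$ by \S\ref{dil}. As in Lemma~\ref{transport}, it follows that $R_j\otimes^{\mathbf L}_QQ'$ is a $\Lambda$-ring. It therefore equals $(P[w]\otimes_QQ')^\flat$, and $R_\bullet\otimes_QQ'$ is a resolution of $A\otimes_QQ'$.

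We claim that $L=\sF$ on the terms of this resolution. This is clear for $Q_{\le t}$, which is a filtered colimit of polynomial rings. The ring $Q_{=t}$, where we also allow $t=\rho$, is the union of the rings $\Lambda[a,b]/(ab-\mu)$ with $a=Y/m_+$, $b=m_-/Y$, and $|m_-|<t<|m_+|$. At a late enough stage $(a',b',\mu')$, we have $a=m'a'$ and $b=m''b'$ with $\mu'\mid m''$ and $\mu'^2\mid\varpi$. Consider a free pair $(R,I)$ with variables $a',b'$ whose ideal contains $\delta=a'b'-\mu'$. Then $u=1+\delta/\mu'$ is invertible in $R\ir$ and $u^{-1}\in1+\mu'^{-1}I$. So $m'a'$ and $m''b'u^{-1}$ lie in $R$, have product $\mu$, and lift $a$ and $b$. Thus each term is a filtered colimit in which cofinally many transition maps factor through free pairs, which gives the claim. By \eqref{res},
\[
L(A\otimes_QQ')\simeq|\sF(R_\bullet\otimes_QQ')|.
\]

We set $R_{j,\ge t}=R_j[m/Y:|m|<t]$ and $L'_t=|\sF(R_{\bullet,\ge t})|$. The colimit of the $L'_t$ is $L(A_{=\rho})$ by the above. By \ref{B}, applied to the covers $\{|Y|\le|m_+|\}\cup\{|Y|\ge|m_-|\}$, and by a passage to the colimit,
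\[
\sF(R_j)\simeq\sF(R_j\otimes_QQ_{\le t})\times_{\sF(R_j\otimes_QQ_{=t})}\sF(R_{j,\ge t}).
\]
As $t$ is generic, we have $Q_{=t}=\cO[M']$ for the group $\Gamma'$ generated by $\Gamma$ and $y$, and $A_{=t}/\varpi=H'_n/\varpi$ for a valued field $H'$. By the choice of the variables $x$, the ring $\cO[M'][x,w]$ surjects onto $H'_0/\varpi$. Thus Proposition~\ref{tube} applies and shows that $\sF(R_j\otimes_QQ_{=t})$ is connected. Geometric realization commutes with fiber products over a termwise connected simplicial space \cite[Lemma 5.5.6.17]{HA}, so we obtain the fiber product in the statement.

It remains to map $L'_t$ to $L(A_{\ge t})$. Let $R'_j=R_j[mU:|m|<t]^\flat$ for a new variable $U$, where $\flat$ refers to the kernel of the map to $A_{\ge t}$ given by $U\mapsto1/y_A$. This is a simplicial ring on whose terms $L=\sF$. The kernel contains $(m/m_1)(YU-1)$ whenever $|m|<t$ and $|m_1|>\rho$. Since $t>\theta\rho$, the element $YU-1$ is topologically nilpotent, so $Y$ is invertible and the $m/Y$ are power bounded in $R_j'^\dagger$. We obtain an $R_j^\dagger$-algebra map $R_{j,\ge t}^\dagger\to R_j'^\dagger$, and hence maps
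\[
L'_t\to|\sF(R'_\bullet)|\to L(A_{\ge t}).
\]
These are compatible with the restrictions to $A_{=t}$ and $A_{=\rho}$, because $U\mapsto1/Y$ defines maps of pairs from $R'_j$ to $R_j\otimes_QQ_{=t}$ and $R_j\otimes_QQ_{=\rho}$.
\end{proof}

\subsection{The sheaf of lifts}\label{sheaf}
Let $B$ be as in Theorem~\ref{poly}; it is a regular domain. We set
\[
\cA=B\ir[s^{\pm1}]\qquad\text{and}\qquad A^0=\Lambda+(B\otimes_{\cO[r]}\Lambda)_{<1}\subset\cA.
\]
Then $A^0$ is an $n$-polydisc for $H=k(r,s)$. Its Berkovich spectrum $K^0$ is the circle $|s|=\frac13$ in the affine line over $B\ir$. For a compact $K\subset K^0$, let $\cA_K$ be the localization of $\cA$ at the elements that vanish nowhere on $K$, and set
\[
A_K=\Lambda+\{a\in\cA_K:|a|<1\text{ on }K\}.
\]
This ring is the colimit of the $A_{K'}$ over the compact neighborhoods $K'$ of $K$. Let $\sL$ be the sheaf of spaces on $K^0$ associated to $U\mapsto L(A_{\ov U})$. We have natural maps $L(A_K)\to\sL(K)$, which are equivalences when $K$ is a point. By \cite[Theorem 7.3.4.9]{HTT}, the functor $K\mapsto\sL(K)$ satisfies descent for finite closed covers and turns filtered intersections into colimits.

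A \emph{region} is a $\Lambda$-ring $A$ with $A^0\subset A\subset\Frac\cA$ such that $A=\Lambda+A_{<1}$ and $A\ir$ is a localization of $\cA$. Its spectrum $K(A)$ is a compact subset of $K^0$, and $A\subset A_{K(A)}$. So we have a natural map $L(A)\to\sL(K(A))$.

\begin{thm}\label{glue}
If a region $A$ is a polydisc, then $L(A)\to\sL(K(A))$ is an equivalence.
\end{thm}

\begin{proof}
We induct on the dimension of the polydisc. For a $0$-polydisc, the gauge is multiplicative and the elements of nonzero gauge become units once we invert $r$ and $1+A_{<1}$. So $K(A)$ is a point and $A^h=A_{K(A)}^h$, which gives the claim.

Let $A$ be an $(n+1)$-polydisc, so that $A/\eta\cong C_n/\eta$ for the curve $C=H[Z]$ with its Gauss norm. Fix a point of $\sL(K(A))$. For a region $A'\supset A$, let $\Phi(A')$ be the fiber of $L(A')\to\sL(K(A'))$ over the image of this point. Suppose that $\Phi(A)$ is not contractible, and fix a map $S^{i-1}\to\Phi(A)$, with $i\ge0$, that does not extend to the $i$-dimensional ball. We call $A'$ \emph{bad} if the induced map to $\Phi(A')$ does not extend either. A filtered union of bad regions is bad. By induction, no $n$-polydisc is bad.

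We well-order the countably many nonzero $y\in H[Z]$ compatibly with the degree, and we choose $\varepsilon_y>0$ with $\eta\prod_y(1+\varepsilon_y)<\theta$. By transfinite induction, we will enlarge $A$ and change $C$ so that each $y$ in turn becomes a quasi-unit. Throughout, $A$ stays bad, $C_n$ stays lci (initially, see Lemma~\ref{lci}), and the isomorphism $A/\eta\cong C_n/\eta$ is kept, with $\eta$ multiplied by $1+\varepsilon_y$ at the step for $y$. At limit stages we take colimits and the infimum of the seminorms.

At the step for $y$, there is nothing to do if $y$ is a quasi-unit. We cannot have $|y|=0$, since division by $y$ would then show that $A$ is an $n$-polydisc. In the remaining case, Lemmas \ref{cut} and \ref{transport} apply. Since $A_{\le t}=\bigcup_{t'>t}A_{\le t'}$, there is a smallest $t\in[0,|y|]$ for which $A_{\le t}$ is bad. It is positive because $A_{\le0}$ is an $n$-polydisc. We replace $A$ and $C$ by $A_{\le t}$ and $(C,|\cdot|_t)$, so that now no $A_{\le t}$ with $t<\rho=|y|$ is bad.

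Let $t$ be as in Proposition~\ref{MV}, and let $\Phi'_t$ be the fiber of $L'_t\to\sL(K(A_{\ge t}))$. The compact $K(A)$ is the union of $K(A_{\le t})$ and $K(A_{\ge t})$, which meet in $K(A_{=t})$. Moreover, $\Phi(A_{=t})$ is contractible because $A_{=t}$ is an $n$-polydisc. Proposition~\ref{MV} therefore gives
\[
\Phi(A)\simeq\Phi(A_{\le t})\times\Phi'_t\qquad\text{and}\qquad\varinjlim_t\Phi'_t\simeq\Phi(A_{=\rho}).
\]
Our sphere bounds in the first factor, so it bounds in no $\Phi'_t$, and $A_{=\rho}$ is bad. We complete the step by replacing $A$ and $C$ by $A_{=\rho}$ and $C[\frac1y]$.

At the end, every nonzero polynomial is a quasi-unit. Thus $A$ is a bad $n$-polydisc, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{poly}}\label{pf-poly}
Let $E$ be the torsor in question. We have $B\cong\cO\langle Z_1,\dots,Z_n\rangle[[r]]/(p-rF)$ for some $F$. The series $F$, the group $G$, the torsor $E$, and its generic section involve only countably many elements of $\cO$, so we may assume that $k$ is countable. By \ref{A} and Lemma~\ref{horrocks}~(b), we may replace $\cO$ by the completion of $\cO[u]_{(p)}$, which makes $k$ infinite. We are now in the setting of \S\ref{sheaf}.

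By \ref{C} and Proposition~\ref{lattice}, the torsor $E$ has sections with integral transition maps over a finite rational cover. This cover pulls back to a closed cover $\{K_\alpha\}$ of $K^0$. By \ref{A}, we may approximate the sections by sections over the $A^h_{K_\alpha}\ir$, whose transition maps then lie in the $G(A^\circ_{K_\alpha\cap K_\beta})$. By Lemma~\ref{integral} and descent for closed covers, this cocycle defines a point $e\in\sL(K^0)$.

The ring $A_K^\dagger$ maps to the ring of germs of analytic functions along $K$ in the affine line over $B\ir$. Hence $\sL$ maps to the sheaf of germs of analytic $G$-torsors, and $e$ maps to the pullback of $E$. By Theorem~\ref{glue}, we have $\sL(K^0)\simeq L(A^0)$. The space $L(A^0)$ is connected: compute it with a resolution that starts from $\Lambda[Z_i/m:|m|>1][x]$, where the $x$ have reductions in $H_0/\varpi$, and apply Proposition~\ref{tube}. Thus $E$ is trivial on a neighborhood of $K^0$, and so on an annulus around $|s|=\frac13$. Lemma~\ref{horrocks}~(a) shows that $E$ is trivial over $B\ir$. \qed

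\section{The Nisnevich conjecture for vertical divisors}\label{sec-Nis}

To deduce Theorem~\ref{main}, we show that our torsor is pulled back from a ring as in Theorem~\ref{poly}. We will use the following form of Newton's lemma twice.

\begin{lemma}\label{newton}
Let $A$ be a ring, let $g,h_1,\dots,h_e\in A$, and let $A'$ be an \'etale $A[\frac1g]$-algebra with $A'/(h)\cong A[\frac1g]/(h)$. For all large $c$, the following holds. For every $A$-algebra $D$ in which $h_i=g^ch'_i$ and that is Henselian along $(gh')$, there is an $A$-algebra map $A'\to D[\frac1g]$ that lifts the given map to $D[\frac1g]/(h')$.
\end{lemma}

\begin{proof}
We present $A'$ by as many equations as variables $x$, such that $x=0$ is the given solution modulo $(h)$. We multiply the equations by a matrix that lifts the inverse of the Jacobian at $0$; for large $c$, this matrix is invertible over $D[\frac1g]$. The equations then have the form $x=\phi(x)$ with $\phi\in(h)+(x)^2$. For large $a$, and $c$ large compared with $a$, the substitution $x=g^ax'$ turns them into $x'=g\phi'(x')$ with $\phi'\in(h')+(x')^2\subset D[x']$. The simple solution $x'=0$ modulo $(gh')$ lifts to $D$.
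\end{proof}

\begin{prop}\label{global}
Let $Y$ be a smooth $\cO[r]$-algebra such that $D=Y/(p,r)$ is a domain, let $F\in Y$, and set $X=Y/(p-rF)$. Let $E$ be a $G$-torsor over $X\ir$ that is trivial over $X[\frac1{rf}]$ for some $f\in Y$ that is nonzero in $D$. For every point $z$ of $\Spec D$, the torsor $E$ is trivial over $\wh{X_z}\ir$.
\end{prop}

\begin{proof}
We may assume that $z$ is closed and that $f$ vanishes at $z$.

\emph{A presentation modulo $(p,r)$.} We apply Gabber's presentation lemma, see \cite[Theorem 3.1.1]{CTHK} and, for finite $k$, \cite[Theorem 1.1]{HK20}. After shrinking around $z$, it gives $S_0=k[z_1,\dots,z_{n-1}][\frac1g]$ and an \'etale map $S_0[T]\to D$ such that $D/(f)$ is an $S_0$-finite quotient of $S_0[T]$ whose ideal generates $fD$. We lift $g$ and the coordinates to obtain $S=\cO[r,z_1,\dots,z_{n-1}][\frac1g]$ and a map $S[T]\to Y$.

Let $\widetilde S$ and $\widetilde Y$ be the Henselizations along $(p,r)$. Then $\widetilde Y/(f)$ is a finite flat quotient of $\widetilde S[T]$, so it is cut out by a monic polynomial, and this polynomial generates $f\widetilde Y$. We translate $T$ so that it is a unit at $z$, invert it in $\widetilde Y$, and replace $T$ by $T^{-1}$. We obtain a flat map $\widetilde S[T]\to\widetilde Y$ and a $P\in\widetilde S[T]$ with
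\[
P(0)=1,\qquad P\widetilde Y=f\widetilde Y,\qquad\widetilde S[T]/(P^j)\cong\widetilde Y/(P^j)\quad\text{for all }j.
\]

\emph{Making $F$ polynomial.} Set $h=p-rF$. The torsor $E$ lifts to the Henselization $A$ of $\widetilde Y\ir$ along $(h)$. Its section away from $P$ lifts to an \'etale neighborhood $A'$ of $\{h=0\}$ in $\Spec A[\frac1P]$. Let $j$ be an exponent given by Lemma~\ref{newton} for $(A,P,h,A')$. We write $F=F_1+w_0P^j$ with $F_1\in\widetilde S[T]$ and $w_0\in\widetilde Y$, and we set
\[
X_1=\widetilde S[T,w]/(p-r(F_1+wP^j)).
\]
This ring maps to $\widetilde Y/(h)$ via $w\mapsto w_0$. The $P$-adic completion of $X_1\ir$ is an $A$-algebra in which $h=r(w-w_0)P^j$. By Lemma~\ref{newton}, over this completion the lift of $E$ has a section away from $P$ that specializes to the given one at $w=w_0$. By formal gluing, we obtain a torsor $E_1$ over $X_1\ir$ that is trivial away from $P$ and pulls back to $E$. We replace $\widetilde S$ by an \'etale neighborhood $S'$ of $\{p=r=0\}$ in $\Spec S$ over which all these data are defined. It suffices to trivialize $E_1$ over $\wh{X_1}\ir$.

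\emph{Clearing the denominator $g$.} For large $c$, Lemma~\ref{newton} gives a map
\[
S'\to S''[\tfrac1g],\qquad\text{where}\quad S''=\cO[z_1,\dots,z_{n-1}][[p',r']]/(p-g^cp')\quad\text{and}\quad r\mapsto g^cr'.
\]
We compose it with $r'\mapsto g^ar'$ for a large $a$. Then $r(F_1+wP^j)$ maps to $g^cr'\Psi(T,w)$ with $\Psi\in S''[T,w]$. For $b\ge0$, let $B_b$ be the $r'$-adic completion of
\[
S''[T',w]/(p'-r'\Psi(g^bT',w)).
\]
The element $r'$ and the two equations form a regular sequence, so $B_b$ is $r'$-torsion free, and
\[
B_b/(r')=k[z_1,\dots,z_{n-1},T',w].
\]
In particular, $B_b$ is a domain. We have a map $X_1\ir\to B_b[\frac1{gr'}]$ with $T\mapsto g^bT'$. Since $g$ is a unit in $X_1$, we also have a map $B_b[\frac1{gr'}]\to\wh{X_1}\ir$. Their composite is the canonical map, because $S'$ is \'etale over $S$.

Since $P(0)=1$, the torsor $E_1$ is trivialized along $T=0$. By Milnor patching \cite[Th\'eor\`eme 2.2]{Fer03}, it descends to a torsor over the subring $\cO+T\cdot X_1\ir$ that is trivial away from $P$. It then descends further, together with this trivialization, to an $\cO$-subalgebra generated by finitely many multiples of $T$. For large $b$, this subalgebra maps into $B_b[\frac1{r'}]$, and $P$ maps to a nonzero element. Thus, over $\wh{X_1}\ir$, the torsor $E_1$ is pulled back from a generically trivial torsor over $B_b[\frac1{r'}]$. The latter is trivial by Theorem~\ref{poly}.
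\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pf-main}
By \cite[Theorem 1.3 (1)]{Ces}, we may assume that $R$ has mixed characteristic $(0,p)$, so that $p=rF$ with $F\in R$. The torsor $E$ is trivial over $R[\frac1{rf}]$ for some $f\notin(r)$. By \cite{Pop19}, the ring $R$ is a filtered colimit of regular local rings essentially of finite type over $\bZ$, and we may take the transition maps to be local. All our data descend to one of these rings, in which $r$ is again a regular parameter.

In (1), we may therefore assume that the Henselian $R$ is excellent and then, by Artin approximation, that it is complete. In this case,
\[
R\cong\cO[[r,z_1,\dots,z_n]]/(p-rF)
\]
for a Cohen ring $\cO$ of the residue field. Reductive groups, their isomorphisms, and their parabolic subgroups lift over Henselian local rings, so $G$ is the base change of a totally isotropic reductive $\cO$-group. By the Popescu theorem \cite[Tag 07GC]{SP}, the ring $\cO[[r,z_1,\dots,z_n]]$ is a filtered colimit of smooth $\cO[r]$-algebras. After descending $F$, $f$, and $E$ to one of them, we conclude from Proposition~\ref{global} that $E$ is trivial.

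In (2), it suffices to trivialize $E$ over $\wh R\ir$. Indeed, $E$ then extends to $R$ by formal gluing, and it is trivial by \ref{A} if $R=R^h$. For this, we may assume that $R$ is a local ring of $\bZ_{(p)}[r,x_1,\dots,x_N]/\mathfrak b$ for an ideal $\mathfrak b$. The regular ring $R/(r)$ is essentially smooth over $\bF_p$. So we may choose elements of $\mathfrak b$ that locally cut it out modulo $(p,r)$ and satisfy the Jacobian criterion. They define a smooth $\bZ_{(p)}[r]$-algebra $Y$, and $R$ is a quotient of a local ring of $Y/(p-rF)$. The quotient map is an isomorphism modulo $r$ and $R$ is $r$-torsion free, so it is an isomorphism. Proposition~\ref{global} with $\cO=\bZ_p$ now gives the claim. \qed

\begin{thebibliography}{EHKSY}

\bibitem[BR83]{BR83} S. M. Bhatwadekar and R. A. Rao, \emph{On a question of Quillen}, Trans. Amer. Math. Soc. \textbf{279} (1983).

\bibitem[\v{C}es]{Ces} K. \v{C}esnavi\v{c}ius, \emph{Torsors on the complement of a smooth divisor}, arXiv:2204.08233.

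\bibitem[\v{C}F]{CF} K. \v{C}esnavi\v{c}ius and R. Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, arXiv:2311.08660.

\bibitem[CTHK]{CTHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler, and B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. \textbf{16} (1997).

\bibitem[EHKSY]{EHKSY} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, and M. Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi \textbf{8} (2020).

\bibitem[Elk73]{Elk73} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973).

\bibitem[Fed]{Fed} R. Fedorov, \emph{On the purity conjecture of Nisnevich for torsors under reductive group schemes}, arXiv:2109.10332.

\bibitem[Fer03]{Fer03} D. Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math. France \textbf{131} (2003).

\bibitem[FK18]{FK18} K. Fujiwara and F. Kato, \emph{Foundations of rigid geometry I}, European Mathematical Society, 2018.

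\bibitem[Gab81]{Gab81} O. Gabber, \emph{Some theorems on Azumaya algebras}, Lecture Notes in Math. \textbf{844} (1981).

\bibitem[Gil02]{Gil02} P. Gille, \emph{Torseurs sur la droite affine}, Transform. Groups \textbf{7} (2002); erratum, ibid. \textbf{10} (2005).

\bibitem[GL]{GL} N. Guo and F. Liu, \emph{Grothendieck--Serre for constant reductive group schemes}, arXiv:2301.12460.

\bibitem[GR03]{GR03} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, 2003.

\bibitem[Guo24]{Guo24} N. Guo, \emph{The Grothendieck--Serre conjecture over valuation rings}, Compos. Math. \textbf{160} (2024).

\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[HK20]{HK20} A. Hogadi and G. Kulkarni, \emph{Gabber's presentation lemma for finite fields}, J. Reine Angew. Math. \textbf{759} (2020).

\bibitem[HTT]{HTT} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. \textbf{170}, 2009.

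\bibitem[Hub94]{Hub94} R. Huber, \emph{A generalization of formal schemes and rigid analytic varieties}, Math. Z. \textbf{217} (1994).

\bibitem[KL15]{KL15} K. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem[Li26]{Li26} Y. Li, \emph{Quillen's local parameter conjecture in dimension four}, arXiv:2610.13469.

\bibitem[Liu26]{Liu26} F. Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

\bibitem[L\"ut77]{Lut77} W. L\"utkebohmert, \emph{Vektorraumb\"undel \"uber nichtarchimedischen holomorphen R\"aumen}, Math. Z. \textbf{152} (1977).

\bibitem[Mac36]{Mac36} S. MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936).

\bibitem[Nis89]{Nis89} Y. Nisnevich, \emph{Rationally trivial principal homogeneous spaces, purity and arithmetic of reductive group schemes over extensions of two-dimensional regular local rings}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989).

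\bibitem[Pop19]{Pop19} D. Popescu, \emph{On a question of Swan}, with an appendix by K. \v{C}esnavi\v{c}ius, Algebr. Geom. \textbf{6} (2019).

\bibitem[Qui70]{Qui70} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. \textbf{17} (1970).

\bibitem[Qui76]{Qui76} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976).

\bibitem[Roi79]{Roi79} M. Roitman, \emph{On projective modules over polynomial rings}, J. Algebra \textb{58} (1979).

\bibitem[SP]{SP} The Stacks Project Authors, \emph{The Stacks project}.

\bibitem[Vaq07]{Vaq07} M. Vaqui\'e, \emph{Extension d'une valuation}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[vdP82]{vdP82} M. van der Put, \emph{Cohomology on affinoid spaces}, Compos. Math. \textbf{45} (1982).

\end{thebibliography}

\end{document}
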